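\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[shortlabels]{enumitem}

\newcommand{\Cantor}{2^\omega}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}_T}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\CC}{\mathsf{CC}_\R}
\newcommand{\DC}{\mathsf{DC}_\R}
\newcommand{\uh}{\mathbin{\upharpoonright}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Cone}{Cone}
\let\term\textbf

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{Part 1 of Martin's Conjecture up to randomness}}
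\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Part 1 of Martin's Conjecture predicts that, under determinacy, a function on the Turing degrees is constant on a cone or above the identity on a cone. Lutz and Siskind proved this for order-preserving and for measure-preserving functions. We prove, in $\ZF+\AD$, a theorem about all functions: a function satisfying neither alternative must push the Martin measure forward to an atomless Borel probability measure, and on a cone its value at $x$ must be random relative to $x$. We do not rule out this last possibility, but it is very restrictive. For instance, part 1 holds for every function which is monotone from Turing reducibility to \emph{any} partial order on the degrees. We also answer one question of Lutz and Siskind on the Rudin-Keisler order, answer half of a second, and show that part 1, for functions on the degrees, is equivalent to a negative answer to the relativized form of the other half.
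\end{abstract}

\tableofcontents

\section{Introduction}

Part 1 of Martin's Conjecture says that a definable function on the Turing degrees either retains all of the information in its input or retains none of it. More precisely, under the Axiom of Determinacy, every Turing-invariant function should be constant in degree on a cone or above the identity on a cone.

Lutz and Siskind~\cite{LS} proved this for two classes of functions. A function $F$ on the Turing degrees is \term{order-preserving} if $x\le_T y$ implies $F(x)\le_T F(y)$, and \term{measure-preserving} if for each real $a$ we have $F(x)\ge_T a$ on a cone. In this paper we drop both hypotheses and determine what an arbitrary counterexample would have to look like. It would have to behave exactly like a real drawn at random from a fixed probability distribution. Part 1 therefore holds for every function with any feature that a random draw lacks, and being order-preserving or measure-preserving are two such features.

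The rest of this introduction states the results, compares them with earlier work and collects the background that we need.

\subsection{Statement of the results}

We write $\D$ for the set of Turing degrees and regard each degree as a countable set of reals. A \term{measure} is a Borel probability measure on $\Cantor$. Say that $F\colon\D\to\D$ \term{avoids} a set $A\subseteq\Cantor$ if $F(x)\cap A=\varnothing$ for all $x$ on a cone.

\begin{definition}
A function $F\colon\D\to\D$ is \term{stochastic}, with \term{law} $\mu$, if $\mu$ is an atomless measure and for every $A\subseteq\Cantor$,
\[
F\text{ avoids }A\iff \mu(A)=0.
\]
\end{definition}

\begin{theorem}[$\ZF+\AD$]\label{thm:main}
Every function $F\colon\D\to\D$ satisfies exactly one of the following.
\begin{enumerate}
\item $F$ is constant on a cone.
\item $F$ is above the identity on a cone.
\item $F$ is stochastic.
\end{enumerate}
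Moreover, if $F$ is stochastic with law $\mu$, then there is a real $a$ such that for all $x$ on a cone:
\begin{enumerate}[(a)]
\item every element of $F(x)$ is $\mu$-random relative to $x$ (Definition~\ref{def:random}), and
\item $a\oplus F(x)$ is the degree of $a\oplus\rho$ for some $\rho$ which is Schnorr random relative to $x$.
\end{enumerate}
\end{theorem}

This falls short of part 1 itself, because we do not know whether stochastic functions exist. It does give an exact criterion for being above the identity.

\begin{definition}
A function $F\colon\D\to\D$ is \term{asymmetric} if there is a binary relation $R$ on $\D$ such that for cofinally many $x$ there are cofinally many $y$ with
\[
R(F(x),F(y))\quad\text{and}\quad \neg R(F(y),F(x)).
\]
\end{definition}

In other words, given the values of $F$ at a degree and at a much larger degree, there is some way of telling which is which.

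\begin{theorem}[$\ZF+\AD$]\label{thm:asym}
A function $F\colon\D\to\D$ is above the identity on a cone if and only if it is asymmetric. In particular, suppose $\preceq$ is any antisymmetric relation on $\D$ and
\[
x\le_T y\implies F(x)\preceq F(y).
\]
Then $F$ is constant on a cone or above the identity on a cone.
\end{theorem}

The two theorems of Lutz and Siskind are the cases where $R$, respectively $\preceq$, is Turing reducibility.

Our last result concerns the Martin measure $U_M$ and the Rudin-Keisler order $\le_{RK}$. For a measure $\mu$, let $U_\mu$ be the filter of sets of degrees whose union is $\mu$-conull. Let $U_L^a$ be the filter obtained in this way from the distribution of $a\oplus r$, where $r$ is chosen by fair coin flips. Let $U_B$ be the filter of sets of degrees whose union is comeager. Under $\AD$, the zero-one laws make $U_L^a$ and $U_B$ ultrafilters. For computable $a$ they are the Lebesgue and Baire ultrafilters of~\cite{LS}.

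\begin{theorem}[$\ZF+\AD$]\label{thm:rk}
Every nonprincipal ultrafilter $V\le_{RK}U_M$ on $\D$ is either $U_M$ or of the form $U_\mu$ with $\mu$ atomless. Furthermore:
\begin{enumerate}[(i)]
\item If $V$ is an ultrafilter on $\D$ and $V\le_{RK}U_M\le_{RK}V$, then $V=U_M$.
\item $U_B\nleq_{RK}U_M$.
\item The following are equivalent: there is no stochastic function; $U_M$ is $\le_{RK}$-minimal among the nonprincipal ultrafilters on $\D$; there is no real $a$ with $U_L^a\le_{RK}U_M$.
\end{enumerate}
\end{theorem}

Item (i) answers Question 4 of~\cite{LS} and item (ii) answers the Baire half of Question 5. Item (iii) reduces Question 3 to the relativized Lebesgue half of Question 5.

\subsection{Prior work}

Slaman and Steel~\cite{SS} proved part 1 for uniformly invariant functions and for regressive functions. The theorems of Lutz and Siskind were proved in $\ZF+\AD+\DC$. Yu~\cite{Yu} has since obtained the order-preserving case from regularity properties alone.

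The closest work to ours began with Steifer's proof~\cite{Steifer} that Turing equivalence is not a universal countable Borel equivalence relation. Building on it, Kjos-Hanssen proved that the analogue of part 1 for Lebesgue measure holds for Borel functions. He deduced that a Borel Turing-invariant function which is not above the identity on a cone is unaffected, on a cone, by joining its input with a random real. Both results are presented, with proofs, by Liu~\cite[Theorems 1.2 and 1.5]{Liu}. Liu showed further that such a function computes only countably many fixed reals on a cone~\cite[Theorem 1.9]{Liu}. He also showed that a Borel homomorphism from Turing equivalence to eventual equality on $\omega^\omega$ is bounded on a cone by a single function~\cite[Theorem 1.12]{Liu}.

Kjos-Hanssen's theorem is an essential input for us, and section~\ref{sec:ignore} only transfers his argument from Borel functions to arbitrary ones. The new step is in section~\ref{sec:measure}, where we use a game to construct a measure from any function which is unaffected by random joins.

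Several ideas in that step have precedents. The principle that an ideal satisfying Fubini's theorem with Lebesgue measure should itself come from a measure is due to Christensen~\cite{Chr} for submeasures and to Farah and Zapletal~\cite{FZ} for definable ccc ideals. We do not use their theorems. Lemma~\ref{lem:weights} is the multiplicative weights proof of the minimax theorem~\cite{FS}. Playing two runs against one strategy is familiar from the proof that $\AD$ excludes nonprincipal ultrafilters on $\omega$. Finally, Day and Marks showed under $\AD_\R$ that the Lebesgue ultrafilter is below $U_M$ exactly when there is a Turing-invariant $f$ with $f(x)$ always $x$-random (see~\cite[section 5.3]{LS}). Theorem~\ref{thm:main} says that, up to a parameter and the choice of randomness notion, every counterexample to part 1 would be of the kind they considered.

\subsection{Technical preliminaries}

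\subsubsection*{Consequences of determinacy}

We work in $\ZF+\AD$ throughout and do not assume $\DC$ or uniformization. We use three standard consequences of $\AD$.
\begin{itemize}
\item Countable choice for reals, $\CC$. In particular, the intersection of countably many sets which contain cones contains a cone.
\item Martin's cone theorem~\cite{Martin}: a cofinal set of degrees contains a cone.
\item For each Borel probability measure on $\Cantor$ or $\Cantor\times\Cantor$, every set is measurable.
\end{itemize}
Measures and Borel sets are coded by reals, so $\CC$ suffices for the classical measure theory we need. This consists of the theorems of Fubini, Lusin and Radon-Nikodym and the isomorphism theorem for atomless measures.

\subsubsection*{Tests}

\begin{definition}\label{def:random}
A \term{$\mu$-test} is a sequence $\langle C_j\rangle_{j\in\N}$ of clopen sets with $\mu(C_j)\le 2^{-j}$. A real \term{fails} the test if it lies in infinitely many $C_j$. It is \term{$\mu$-random relative to $x$} if it fails no $\mu$-test computable from $x$.
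\end{definition}

Here clopen sets are given as finite lists of strings. For Lebesgue measure this is one of the standard characterizations of Schnorr randomness (see~\cite[section 7.1]{DH}).

\begin{lemma}\label{lem:tests}
Let $\mu$ be a measure.
\begin{enumerate}
\item For every $\mu$-null set $A$ there is a $\mu$-test which all elements of $A$ fail.
\item If $\mu$ is atomless, then for all $x$ on a cone, no real computable from $x$ is $\mu$-random relative to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, take open sets $W_i\supseteq A$ with $\mu(W_i)\le 2^{-i-1}$ and write each as a disjoint union of cylinders. List all of these cylinders in one sequence. Their measures sum to at most $1$, and each element of $A$ lies in infinitely many terms. Cut the sequence into consecutive finite blocks so that the terms from block $j$ onward have total measure at most $2^{-j}$, and let $C_j$ be the union of block $j$.

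For the second, compactness gives numbers $\ell_j$ such that every cylinder of length $\ell_j$ has measure at most $2^{-j}$. If $x$ computes $\langle\ell_j\rangle_j$ and $c$, then the cylinders determined by $c\uh\ell_j$ form an $x$-computable test which $c$ fails.
\end{proof}

\subsection{Notation and conventions}

\begin{itemize}
\item A function on $\D$ is applied to a real by applying it to the degree of that real. Every Turing-invariant function on $\Cantor$ induces a function on $\D$, so our results cover the usual formulation of the conjecture.
\item $\lambda$ is Lebesgue measure on $\Cantor$, and $r\sd z$ is the bitwise sum of $r$ and $z$ modulo $2$. For sets, $\sd$ is symmetric difference.
\item $\Phi_0,\Phi_1,\ldots$ lists the Turing functionals, and $\Cone(b)=\{x\mid x\ge_T b\}$.
\item $U_M$ consists of the sets of degrees containing a cone. For an ultrafilter $U$, we put $F_*U=\{A\mid F^{-1}(A)\in U\}$, and $V\le_{RK}U$ means that $V=F_*U$ for some $F$.
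\end{itemize}

\section{Functions Which Ignore Randomness}\label{sec:ignore}

The proof of Theorem~\ref{thm:main} has two halves, which meet at the following definition. We state it for set-valued functions, of which functions into $\D$ are a special case.

\begin{definition}
Let $S$ assign a nonempty set of reals to each Turing degree. We say $S$ \term{ignores randomness} if for cofinally many $z$ there is a countable set $Y$ such that $S(z\oplus r)\subseteq Y$ for $\lambda$-almost every $r$. As before, $S$ \term{avoids} $A$ if $S(x)\cap A=\varnothing$ on a cone.
\end{definition}

In this section we show that a function on the degrees which is not above the identity ignores randomness. We rely on the following theorem.\footnote{Its hypothesis is $\Pi^1_1$ and its conclusion is $\Sigma^1_2$ in a Borel code $u$ for $f$. By applying it in $L[u]$, we may therefore use it without the Axiom of Choice.}

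\begin{theorem}[Kjos-Hanssen; see {\cite[Theorem 1.2]{Liu}}]\label{thm:kh}
Let $f\colon\Cantor\to\Cantor$ be Borel and Turing-invariant. Then either there is a single Turing degree containing $f(r)$ for $\lambda$-almost every $r$, or $f(r)\ge_T r$ for $\lambda$-almost every $r$.
\end{theorem}

To apply it to a function on $\D$, we need Borel representatives for the values almost everywhere. These come from a well-known consequence of $\AD$, whose proof we recall.

\begin{lemma}[$\ZF+\AD$]\label{lem:unif}
Let $\nu$ be a measure and let $P\subseteq\Cantor\times\Cantor$ have all vertical sections nonempty. Then there is a Borel function $g$ with $(y,g(y))\in P$ for $\nu$-almost every $y$.
\end{lemma}

\begin{proof}
By $\CC$, among the Borel sets on which $P$ has a Borel uniformization there is one of largest measure. So it is enough to find such a set of positive measure inside any given Borel set $B$ with $\nu(B)>0$.

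Fix $0<\varepsilon<\nu(B)$ and consider the unfolded covering game. In round $k$, player 1 plays bits $y(k)$ and $c(k)$, and player 2 plays a clopen set $D_k$ with $\nu(D_k)\le\varepsilon 8^{-k-1}$. Player 1 wins if $(y,c)\in P$ and $y\in B\setminus\bigcup_k D_k$.

A strategy for player 2 has at most $4^{k+1}$ possible responses in round $k$, so all of its responses together have measure at most $\varepsilon$. They do not cover $B$, so the strategy is not winning. Hence player 1 has a winning strategy. The pairs $(y,c)$ which it produces form an analytic set $P'\subseteq P$ whose projection lies in $B$. Player 2 can cover any null set, by grouping cylinders as in Lemma~\ref{lem:tests}, so this projection has positive measure. By the Jankov-von Neumann theorem~\cite[Theorem 18.1]{Kechris}, $P'$ has a measurable uniformization, and this is Borel on a Borel set of positive measure.
\end{proof}

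\begin{proposition}[$\ZF+\AD$]\label{prop:ignore}
If $F\colon\D\to\D$ is not above the identity on a cone, then $F$ ignores randomness.
\end{proposition}

\begin{proof}
By the cone theorem, there is $b$ such that $F(x)\ngeq_T x$ for all $x\ge_T b$. Fix $z\ge_T b$. We show that $F(z\oplus r)$ is the same for almost every $r$.

Let $\theta_e(r)=\Phi_e(r)$ if $\Phi_e(r)$ is total and Turing equivalent to $r$, and let $\theta_e(r)=r$ otherwise. These maps are Borel and their values at $r$ list the degree of $r$. Put $\nu=\sum_e 2^{-e-1}(\theta_e)_*\lambda$. Lemma~\ref{lem:unif} gives a Borel function $g$ and a $\nu$-null Borel set $A$ with $g(y)\in F(z\oplus y)$ for all $y\notin A$. The set $A^*=\bigcup_e\theta_e^{-1}(A)$ is Borel, $\lambda$-null and Turing-invariant, and it contains $A$. Let $f$ agree with $g$ outside $A^*$ and be constant on $A^*$. Then $f$ is Borel and Turing-invariant, and $f(r)\in F(z\oplus r)$ for almost every $r$.

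It remains to exclude the second alternative of Theorem~\ref{thm:kh}, which we do as in~\cite[Lemma 1.6]{Liu}. Suppose $F(z\oplus r)\ge_T r$ almost everywhere. The map $r\mapsto r\sd z$ preserves both $\lambda$ and the degree of $z\oplus r$, so also $F(z\oplus r)\ge_T r\sd z$ almost everywhere. Then $F(z\oplus r)\ge_T z\oplus r$ for some $r$, contrary to the choice of $b$.
\end{proof}

\section{How to Find a Measure}\label{sec:measure}

This section proves the second half of Theorem~\ref{thm:main}, in the following general form.

\begin{theorem}[$\ZF+\AD$]\label{thm:measure}
Suppose $S$ ignores randomness.
\begin{enumerate}
\item There is a measure $\mu$ whose null sets are exactly the sets which $S$ avoids.
\item Let $\nu$ be any measure such that $S$ avoids every $\nu$-null set. Then for all $x$ on a cone, every element of $S(x)$ is $\nu$-random relative to $x$.
\end{enumerate}
\end{theorem}

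We first find some measure for which the elements of $S(x)$ are random, and then adjust it.

\subsection{A game which produces a measure}

We need a finite lemma. It says that if an opponent can answer each probability distribution with a small set, then by choosing our distribution at random we can make every single point unlikely to be in the answer.

\begin{lemma}\label{lem:weights}
Let $n,k\in\N$ and $M=2^{n+k+1}$. Suppose that to each rational probability distribution $p$ on $\{0,1\}^n$ is assigned a set $O(p)\subseteq\{0,1\}^n$ with $p(O(p))\le 2^{-k}$. Then there are rational distributions $p^0,\ldots,p^{M-1}$ such that each string belongs to $O(p^j)$ for at most $2^{1-k}M$ values of $j$. They can be computed uniformly from $n$, $k$ and the assignment.
\end{lemma}

\begin{proof}
Recursively, let $m_j(s)$ be the number of $i<j$ with $s\in O(p^i)$, let $Z_j=\sum_s 2^{m_j(s)}$, and let $p^j(s)=2^{m_j(s)}/Z_j$. Then $Z_0=2^n$ and\[
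Z_{j+1}=Z_j\bigl(1+p^j(O(p^j))\bigr)\le Z_j(1+2^{-k}).
\]
Since $\log_2(1+t)\le 3t/2$ for $t\ge0$ and $n\le 2^{-k-1}M$, every string $s$ satisfies
\[
m_M(s)\le\log_2 Z_M\le n+\tfrac32\, 2^{-k}M\le 2^{1-k}M.\qedhere
\]
\end{proof}

\begin{proposition}[$\ZF+\AD$]\label{prop:game}
If $S$ ignores randomness, then there is a measure $\mu_0$ such that for all $x$ on a cone, every element of $S(x)$ is $\mu_0$-random relative to $x$.
\end{proposition}

\begin{proof}
We define a game, show that player 1 has no winning strategy, and read $\mu_0$ off from a winning strategy for player 2.

\medskip\noindent\textbf{Informal description of the game.}
Player 1 builds a test one clopen set at a time, hoping to catch an element of $S$ evaluated at the degree of the run. Each set must be small, but player 2 decides what ``small'' means, and may use a new probability distribution in every round. Both players also have moves whose only purpose is to code information into the run.

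\medskip\noindent\textbf{Formal description of the game.}
Round $k$ consists of three moves.
\begin{enumerate}
\item Player 1 plays a number $n_k$.
\item Player 2 plays a rational probability distribution $p_k$ on $\{0,1\}^{n_k}$ and a number $b_k$.
\item Player 1 plays a set $O_k\subseteq\{0,1\}^{n_k}$ with $p_k(O_k)\le 2^{-k}$, and a bit $a_k$.
\end{enumerate}
All moves are coded by natural numbers, and a legal move is always available. Let $w$ be the sequence of all moves. Player 1 wins if there is $c\in S(w)$ such that $c\uh n_k\in O_k$ for infinitely many $k$.

\medskip\noindent\textbf{Player 1 has no winning strategy.}
Let $\tau$ be a strategy for player 1. Choose $z\ge_T\tau$ and a countable set $Y$ such that $S(z\oplus r)\subseteq Y$ for almost every $r$. For each $r$ we define a run $w_r$ against $\tau$, in which player 2 uses the bits of $r$ as coin flips.

Let $s_k$ be the initial segment of $r$ used before round $k$. In round $k$, after $\tau$ plays $n_k$, let $b_k$ code the pair $(z(k),s_k)$. For each rational distribution $p$, let $O(p)$ be the set with which $\tau$ would answer the move $(p,b_k)$. Take $p^0,\ldots,p^{M-1}$ from Lemma~\ref{lem:weights}. Player 2 reads the next $n_k+k+1$ bits of $r$ as a number $j<M$ and plays $(p^j,b_k)$.

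The run $w_r$ is computable from $z\oplus r$, and the numbers $b_k$ recover $z$ and $r$. So $w_r\equiv_T z\oplus r$, and hence $S(w_r)\subseteq Y$ almost surely. Now fix a real $c$. Conditional on $s_k$, the number $n_k$ and the sets $O(p^j)$ are determined and $j$ is uniformly distributed. Therefore
\[
\lambda\{r\mid c\uh n_k\in O_k\text{ in the run }w_r\}\le 2^{1-k}.
\]
By the Borel-Cantelli lemma, almost surely each of the countably many $c\in Y$ has $c\uh n_k\in O_k$ only finitely often. So $\tau$ loses the run $w_r$ for almost every $r$.

\medskip\noindent\textbf{Defining the measure.}
By determinacy, player 2 has a winning strategy $\sigma$. By a \emph{position} we mean a finite sequence of complete rounds played according to $\sigma$. For a position $\pi$, let $k(\pi)$ be its number of rounds and let $\#\pi$ be its number in a fixed computable coding of finite sequences.

Let $p_{\pi,n}$ be the distribution which $\sigma$ plays when player 1 continues $\pi$ with the number $n$. We regard it as a measure on $\Cantor$ by putting the mass of each string $s$ on the real $s000\ldots$. The space of measures is compact and metrizable in the weak topology, so for each $\pi$ we can fix a limit point $\nu_\pi$ of the sequence $\langle p_{\pi,n}\rangle_n$. Let $\mu_0$ be the normalization of $\sum_\pi 2^{-\#\pi-1}\nu_\pi$. This sum has total mass at most $1$, so
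\[
\nu_\pi\le 2^{\#\pi+1}\mu_0\quad\text{for every position }\pi.
\]

\medskip\noindent\textbf{The measure works.}
Let $x\ge_T\sigma$ and let $\langle C_j\rangle_j$ be a $\mu_0$-test computable from $x$. We must show that no element of $S(x)$ fails it.

Put $J(\pi)=\#\pi+k(\pi)+3$. If $W$ is a finite union of sets $C_j$ with $j\ge J(\pi)$, then
\[
\nu_\pi(W)\le 2^{\#\pi+1}\cdot 2^{1-J(\pi)}<2^{-k(\pi)}.
\]
Since $W$ is clopen, there are arbitrarily large $n$ with $p_{\pi,n}(W)\le 2^{-k(\pi)}$. Using $\sigma$, we can search for such an $n$ which is large enough that $W$ is a union of cylinders of length $n$. It is then legal for player 1 to continue $\pi$ with this $n$ and, after $\sigma$ replies, with the strings of length $n$ that make up $W$. We call this \emph{playing $W$ at $\pi$}.

Player 1 would like to play every $C_j$ in this way. A single run may not allow it, since the bound $J$ at the next position depends on the move just made. So we use two runs, each of which covers the sets that the other has to skip.

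Both runs start at the empty position, and we put $j_0=J(\varnothing)$. At stage $t$, let $\pi$ be the current position of run $t\bmod 2$ and let $\pi'$ be the current position of the other run. Assume inductively that $J(\pi)\le j_t$. Put
\[
j_{t+1}=\max\{j_t+1,\ J(\pi')\},
\]
and extend $\pi$ by one round, in which player 1 plays $\bigcup_{j_t\le j<j_{t+1}}C_j$ together with the bit $x(k(\pi))$. The inductive assumption holds at stage $t+1$ by the choice of $j_{t+1}$.

Both runs are infinite and computable from $x$, and each computes $x$ from the bits $a_k$. So both have the same degree as $x$. Since $\sigma$ wins both, each $c\in S(x)$ lies in only finitely many of the sets played. These sets are the unions of consecutive finite blocks of $\langle C_j\rangle_{j\ge j_0}$, so $c$ lies in only finitely many $C_j$.
\end{proof}

\subsection{Adjusting the measure}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
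Take $\mu_0$ from Proposition~\ref{prop:game}. The sets which $S$ avoids form a $\sigma$-ideal. It does not contain $\Cantor$, because the values of $S$ are nonempty. By Lemma~\ref{lem:tests}, it contains every $\mu_0$-null set.

\medskip\noindent\textbf{Item 1.}
By $\CC$, among the Borel sets which $S$ avoids there is one, $B$, of largest $\mu_0$-measure. We have $\mu_0(B)<1$, since otherwise $S$ would avoid $\Cantor$. Let $\mu$ be $\mu_0$ conditioned on the complement of $B$.

A $\mu$-null set is contained in the union of $B$ and a $\mu_0$-null set, so $S$ avoids it. Conversely, suppose $S$ avoids $A$ and $A$ is not $\mu$-null. As $A$ is measurable, $A\setminus B$ contains a Borel set of positive $\mu_0$-measure. Adding this set to $B$ contradicts the choice of $B$.

\medskip\noindent\textbf{Item 2.}
The idea is to convert $\nu$-tests into $\mu_0$-tests by discarding the region where $\mu_0$ is much larger than $\nu$. By the Lebesgue decomposition, there are a $\nu$-null Borel set $A$ and a Borel function $h\colon\Cantor\to[0,\infty)$ such that $\mu_0(X\setminus A)=\int_X h\,d\nu$ for all Borel $X$. Let
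\[
E_j=A\cup\{c\mid h(c)>2^{j/2}\},
\]
and choose clopen sets $D_j$ with $\mu_0(D_j\sd E_j)\le 2^{-j}$. The set $N$ of reals lying in infinitely many $D_j\sd E_j$ is $\mu_0$-null.

Let $x$ be large enough that it computes $\langle D_j\rangle_j$, that $S(x)$ is disjoint from $A\cup N$, and that the conclusion of Proposition~\ref{prop:game} holds. Let $c\in S(x)$. For all large $j$ we have $c\notin E_j$ and $c\notin D_j\sd E_j$, and so $c\notin D_j$.

Now let $\langle C_j\rangle_j$ be a $\nu$-test computable from $x$. Then
\[
\mu_0(C_j\setminus D_j)\le\mu_0(C_j\setminus E_j)+2^{-j}\le 2^{-j/2}+2^{-j}\le 2^{1-j/2}.
\]
Hence the sets $(C_{2i+4}\setminus D_{2i+4})\cup(C_{2i+5}\setminus D_{2i+5})$, for $i\in\N$, form an $x$-computable $\mu_0$-test. The real $c$ does not fail this test, so it does not fail $\langle C_j\rangle_j$.
\end{proof}

\section{Part 1 of Martin's Conjecture up to Randomness}

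\subsection{Proof of the main theorem}

The following lemma lets us replace any atomless measure by Lebesgue measure, at the cost of a parameter.

\begin{lemma}\label{lem:iso}
For every atomless measure $\mu$ there are a Borel function $h$ and a real $a$ such that $h_*\mu=\lambda$ and $a\oplus c\equiv_T a\oplus h(c)$ for $\mu$-almost every $c$.
\end{lemma}

\begin{proof}
Take a Borel bijection $h\colon\Cantor\to\Cantor$ with $h_*\mu=\lambda$~\cite[Theorem 17.41]{Kechris}. By Lusin's theorem, $h$ is continuous on each of countably many compact sets whose union is conull. Its restriction to each of these is a homeomorphism onto its image. Let $a$ compute codes for all of these restrictions and their inverses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $F$ is not above the identity on a cone. By Proposition~\ref{prop:ignore} and Theorem~\ref{thm:measure}, the sets which $F$ avoids are the null sets of some measure $\mu$. If $\mu$ has an atom $c$, then $F$ does not avoid $\{c\}$. In that case $F(x)$ is the degree of $c$ for cofinally many $x$, and so on a cone. If $\mu$ has no atom, then $F$ is stochastic.

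Next we check that the three cases are exclusive. This is clear for the first two. Suppose $F$ is stochastic with law $\mu$. Every degree is $\mu$-null, so $F$ is not constant on a cone. For each $e$, only countably many reals $b$ satisfy $\mu\{c\mid\Phi_e(c)=b\}>0$. So some cone is $\mu$-null, and $F$ avoids it. Thus $F$ is not above the identity on a cone.

In particular, a stochastic $F$ ignores randomness, and (a) follows from item 2 of Theorem~\ref{thm:measure}. For (b), take $h$ and $a$ from Lemma~\ref{lem:iso} and let $S(x)=\{h(c)\mid c\in F(x)\}$. Then $S$ ignores randomness and avoids every $\lambda$-null set. So on a cone, $h(c)$ is Schnorr random relative to $x$ for every $c\in F(x)$. Since $F$ avoids the $\mu$-null set of $c$ with $a\oplus c\not\equiv_T a\oplus h(c)$, we can take $\rho=h(c)$ for any $c\in F(x)$.
\end{proof}

\subsection{Functions which preserve an arbitrary order}

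Observe that if $F$ avoids exactly the $\mu$-null sets, then $F_*U_M=U_\mu$. Indeed, $F(x)$ belongs to a given set of degrees on a cone exactly when $F$ avoids the union of all the other degrees. The feature of $U_\mu$ that we will exploit is that two independent samples from $\mu$ are interchangeable.

\begin{lemma}[$\ZF+\AD$]\label{lem:fubini}
Let $\mu$ be a measure and let $Q\subseteq\Cantor\times\Cantor$ be disjoint from its transpose. Then it is not the case that for $\mu$-almost every $c$, for $\mu$-almost every $d$, $(c,d)\in Q$.
\end{lemma}

\begin{proof}
Otherwise, since $Q$ is measurable, Fubini's theorem gives $(\mu\times\mu)(Q)=1$. The transpose of $Q$ then also has measure $1$, so it meets $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
If $F$ is above the identity on a cone, then Turing reducibility witnesses that it is asymmetric.

Conversely, suppose $R$ witnesses that $F$ is asymmetric, but $F$ is not above the identity on a cone. By Proposition~\ref{prop:ignore} and Theorem~\ref{thm:measure}, $F_*U_M=U_\mu$ for some measure $\mu$. Let $R^*(\bm c,\bm d)$ mean that $R(\bm c,\bm d)$ holds and $R(\bm d,\bm c)$ fails. Applying the cone theorem to both quantifiers in the definition of asymmetry, we get
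\[
\bigl\{\bm c\mid\{\bm d\mid R^*(\bm c,\bm d)\}\in U_\mu\bigr\}\in U_\mu.
\]
This contradicts Lemma~\ref{lem:fubini}, applied to the set of pairs of reals whose degrees satisfy $R^*$.

Finally, suppose $F$ is monotone for the antisymmetric relation $\preceq$ and is not constant on a cone. For each $x$, the cone theorem gives a cone of $y\ge_T x$ on which $F(y)\ne F(x)$. For these $y$ we have $F(x)\preceq F(y)$ and $F(y)\npreceq F(x)$. So $F$ is asymmetric.
\end{proof}

Here is a second class of functions to which Theorem~\ref{thm:main} applies. Its definition also makes no reference to how the values are ordered.

\begin{corollary}[$\ZF+\AD$]
Suppose the fibers of $F\colon\D\to\D$ are directed: whenever $F(x_0)=F(x_1)$, there is $y\ge_T x_0\oplus x_1$ with $F(y)=F(x_0)$. Then $F$ is constant on a cone or above the identity on a cone.
\end{corollary}

\begin{proof}
Otherwise $F$ is stochastic with some law $\mu$. By (a) and Lemma~\ref{lem:tests}, there is $b$ such that $F(y)\nleq_T y$ for all $y\ge_T b$. Let
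\[
W=\{(c,r)\mid c\in F(x)\text{ for some }x\ge_T b\oplus r\}.
\]
For each $r$, the function $F$ avoids $\{c\mid(c,r)\notin W\}$. So $W$ is conull for $\mu\times\lambda$. The map $(c,r)\mapsto(c,r\sd c)$ preserves this measure, so there are $c$ and $r$ with both $(c,r)$ and $(c,r\sd c)$ in $W$. Let $x_0$ and $x_1$ witness this. Then $F(x_0)$ and $F(x_1)$ both equal the degree of $c$, and $x_0\oplus x_1\ge_T b\oplus c$. Directedness now gives $y\ge_T b$ with $F(y)\le_T y$, a contradiction.
\end{proof}

\subsection{Relation to part 2 of Martin's Conjecture}

The first instance of part 2 of Martin's Conjecture says that a Turing-invariant function which is strictly above the identity on a cone is above the jump on a cone. This instance alone excludes stochastic functions.

\begin{corollary}[$\ZF+\AD$]
Suppose the Turing-invariant function $f\colon\Cantor\to\Cantor$ is a counterexample to part 1, and let $g(x)=x\oplus f(x')$. Then $g$ is Turing-invariant, and on a cone, $x<_T g(x)$ and $x'\nleq_T g(x)$.
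\end{corollary}

\begin{proof}
Invariance is clear. By (b), for $x$ on a cone we have $g(x)\equiv_T x\oplus\rho$ with $\rho$ Schnorr random relative to $x'$. In particular, $\rho\nleq_T x$.

Fix $e$ and let $W_n$ be the open set of $r$ such that $\Phi_e(x\oplus r)$ converges and agrees with $x'$ on all inputs below $n$. Since $x'\nleq_T x$, the usual majority vote argument shows that $\bigcap_n W_n$ is null. Both the sets $W_n$ and their measures are uniformly computable from $x'$, the former as enumerations of cylinders. So the construction in Lemma~\ref{lem:tests} can be carried out computably in $x'$, and $\rho\notin\bigcap_n W_n$. Thus $\Phi_e(x\oplus\rho)\ne x'$.
\end{proof}

\section{Ultrafilters Below the Martin Measure}

\begin{proof}[Proof of Theorem~\ref{thm:rk}]
Let $V=F_*U_M$. If $F$ is constant on a cone, then $V$ is principal. If $F$ is above the identity on a cone, then $V$ contains every cone, so $V=U_M$. Otherwise $F$ is stochastic with some law $\mu$, and $V=U_\mu$.

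\medskip\noindent\textbf{Item (i).}
We claim that $U_M\nleq_{RK}U_\mu$ for every measure $\mu$. Suppose $G_*U_\mu=U_M$. Then for every $c$, we have $G(c)<_T G(d)$ for $\mu$-almost every $d$, which contradicts Lemma~\ref{lem:fubini}. Principal ultrafilters also have the form $U_\mu$, so (i) follows.

\medskip\noindent\textbf{Item (ii).}
The ultrafilter $U_B$ is nonprincipal, and it differs from $U_M$ because nontrivial cones are meager. So if $U_B=F_*U_M$, then $F$ is stochastic with some law $\mu$. As $\mu$ is atomless, a countable dense set has open neighborhoods of arbitrarily small measure, so there is a comeager $\mu$-null set $A$. The set of degrees which meet $A$ belongs to $U_B$. It does not belong to $F_*U_M$, since $F$ avoids $A$. This is a contradiction.

\medskip\noindent\textbf{Item (iii).}
If there is no stochastic function, then $U_M$ is the only nonprincipal ultrafilter on $\D$ below $U_M$, so it is minimal. If $U_M$ is minimal, then no $U_L^a$ is below it, because $U_L^a$ is nonprincipal and $U_M\nleq_{RK}U_L^a$ by the claim above. Finally, suppose $F$ is stochastic with law $\mu$. Take $h$ and $a$ from Lemma~\ref{lem:iso} and put $G(x)=a\oplus F(x)$. For a Turing-invariant set $A$,
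\begin{align*}
G(x)\subseteq A\text{ on a cone}&\iff\mu\{c\mid a\oplus c\in A\}=1\\
&\iff\mu\{c\mid a\oplus h(c)\in A\}=1\\
&\iff\lambda\{r\mid a\oplus r\in A\}=1.
\end{align*}
So $G_*U_M=U_L^a$.
\end{proof}

\section{Generalization to Other Equivalence Relations}

Theorem~\ref{thm:measure} makes no use of the Turing degrees of the values of $S$. This lets us replace the target by any countable Borel equivalence relation.

\begin{theorem}[$\ZF+\AD$]
Let $E$ be a countable Borel equivalence relation on $\Cantor$, and let $f\colon\Cantor\to\Cantor$ satisfy $x\equiv_T y\implies f(x)\mathrel E f(y)$. Then either $f$ is countable-to-one on a cone, or there is a measure $\mu$ such that for every $E$-invariant set $A$,
\[
f(x)\in A\text{ on a cone}\iff\mu(A)=1.
\]
\end{theorem}

\begin{proof}
The relation $E$ Borel embeds into the orbit relation of the shift action of the free group $\mathbb F_2$ on $2^{\mathbb F_2}$~\cite[Proposition 1.8]{DJK}, and shifts preserve Turing degree. So there is an injection $\iota\colon\Cantor\to\Cantor$ sending $E$-equivalent reals to Turing equivalent reals, and $\iota\circ f$ is Turing-invariant.

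If $\iota\circ f$ is above the identity on a cone, then $f$ is countable-to-one on that cone. Otherwise, by Proposition~\ref{prop:ignore}, for cofinally many $z$ the value $f(z\oplus r)$ lies in a fixed countable set for almost every $r$. So the function $S(x)=[f(x)]_E$ ignores randomness, and we can apply Theorem~\ref{thm:measure}.
\end{proof}

\section{Questions}

By Theorems~\ref{thm:main} and~\ref{thm:rk}, a negative answer to the following question is equivalent to part 1 of Martin's Conjecture for functions on the Turing degrees.

\begin{question}
Is there a real $a$ such that $U_L^a\le_{RK}U_M$?
\end{question}

\noindent Theorem~\ref{thm:measure} would also suffice if the measure it produces always had an atom. This suggests a stronger problem.

\begin{question}
If $S$ ignores randomness, must there be a real which belongs to $S(x)$ for all $x$ on a cone?
\end{question}

\end{document}
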